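# The local behavior of least-perimeter partitions and a regular solution of Kelvin's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ it is shown that the least perimeter per unit volume needed to divide $\mathbb R^d$ into cells of volume at most one is attained by a regular foam. Its cells are connected and have uniformly bounded geometry, no compactly supported change improves it, and for $d=3$ it obeys Plateau's laws. A modification gives a regular minimizer whose cells have volume exactly one but need not be connected. The same method shows that Almgren's almost-minimality inequality for bubble clusters holds with a constant that depends only on the dimension and the smallest volume.

*AMS subject classifications.* 49Q20, 49Q10, 52C22.
*Key words.* Kelvin problem, minimal clusters, pressure, micro–macro inequalities.

## 1. Introduction

Least-perimeter partitions are the standard model of a soap froth. In 1887 Kelvin [20] asked how to divide space into cells of equal volume with least area, and Weaire and Phelan [22] later improved on his candidate. The planar problem was solved by Hales [9]. For $d\ge3$ no minimizer has been identified, and it is not known whether a periodic one exists.

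A *partition* of $\mathbb R^d$, $d\ge 2$, is a countable family $E=(E_i)$ of Borel sets, the *cells*, which are disjoint and cover $\mathbb R^d$ up to null sets, and whose perimeter measure
$$\mu_E=\tfrac12\sum_i|D1_{E_i}|$$
is locally finite. We write $P(E;U)=\mu_E(U)$, and $P(E)$ for the total mass. Call $E$ *admissible* if $|E_i|\le1$ for all $i$, and set
$$\theta(E)=\limsup_{R\to\infty}\frac{P(E;B(0,R))}{|B(0,R)|},\qquad \kappa_d=\inf\{\theta(E): E\text{ admissible}\}.\tag{1.1}$$
A *solution of Kelvin's problem* is an admissible partition with $\theta(E)=\kappa_d$. The infimum is the same for cells of volume exactly one (see [15] or Theorem 5.1). The weaker constraint is the one preserved under limits, because part of a cell may escape to infinity.

Morgan [15] proved that a solution exists. He glued nearly optimal partitions along concentric spheres and then readjusted the volumes. This construction gives no equilibrium along the seams and no control of the cells. It leaves open whether Kelvin's problem has a solution that is a regular foam; see [14, 18] for earlier discussions of the existence problem. Regular minimizers are known among periodic partitions with a fixed number of cells per period [6, 16], but that is a smaller class of competitors.

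The obstacle is a lack of uniformity. Let $E\triangle F$ be the set of points whose labels in $E$ and $F$ differ. We call $E$ *$\Lambda$-minimal* if
$$P(E;B)\le P(F;B)+\Lambda\,|E\triangle F|\tag{1.2}$$
whenever $B$ is an open ball of radius at most $1/\Lambda$ and $E\triangle F\Subset B$. For $\Lambda=0$ all balls are allowed. By Almgren's theory [2, 12], a minimizing cluster of $N$ cells is $\Lambda$-minimal for some $\Lambda$, and its regularity follows from this. However, $\Lambda$ depends on the cluster, so no estimate survives as $N\to\infty$. Even in the plane, the asymptotic results of [4, 5] assume a priori bounds on the cells, such as a bounded diameter or a lower bound for the area of their components.

We prove the following, in every dimension.

- A minimizing cluster, or a minimizing partition of a cubic torus, whose prescribed volumes are all at least $v_*$ is $\Lambda$-minimal with $\Lambda=c(d)\,v_*^{-1/d}$, whatever the number of cells (Theorem 3.1).
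- Kelvin's problem has a regular solution with connected cells of uniformly bounded geometry. It minimizes perimeter under all compactly supported admissible changes (Theorem 4.1).
- It also has a regular solution with all volumes equal to one (Theorem 5.1).

We do not prove that one solution has all these properties at once. Some cells in Theorem 4.1 may have volume less than one, and the cells in Theorem 5.1 may be disconnected.

Our aim of bounding single cells through increments of the optimal value follows Graf, Luschgy and Pagès [8]. They compare an optimal quantizer with those obtained by inserting or deleting one point. The resulting *micro–macro inequalities* tie every single Voronoi cell to an increment of the optimal error, and a "differentiated" form of the global asymptotics bounds that increment. For foams, the increments are the derivatives of the least perimeter with respect to the volumes, that is, the pressures. We bound them by the following two comparisons.

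- An *insertion inequality*: a piece of volume $t$ can be split off any cell at cost $O(t^{(d-1)/d})$, regardless of the shape of the cell.
- A *transfer inequality*: volume can be moved between two cells at a cost given by their pressure difference, plus a quadratic error that does not depend on their distance.

A transfer can be undone by splitting off a piece and changing its label. Since the cost of splitting is sublinear, pressure differences cannot be large. We apply this to a problem in which the volume constraints are replaced by a penalty. Such penalizations are classical (see [7] for a single set); what matters here is that the penalty constant is universal.

Section 2 contains the density estimates and the two inequalities. Section 3 treats prescribed volumes, and Section 4 constructs the optimal foam. Section 5 deals with unit volumes and with arbitrary solutions.

**Additional notation.** $\mathcal H$ is $(d-1)$-dimensional Hausdorff measure, $\omega_d=|B(0,1)|$, and $\mathbb T_L=\mathbb R^d/L\mathbb Z^d$. For a set $A$, $\operatorname{Per}(A)$ is its perimeter and $\partial^*A$ its reduced boundary. A cell *meets* a set if their intersection has positive measure. Null cells are ignored, and new labels are always available. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

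## 2. Basic inequalities for almost minimal partitions

We use two standard facts (see [3, Section 4.4] and [12, Chapter 16]).

First, $\mu_E$ is the restriction of $\mathcal H$ to the union of the disjoint *interfaces* $\partial^*E_i\cap\partial^*E_j$. Merging two cells removes exactly their interface.

Second, let $U$ be a bounded open Lipschitz set, and let $G$ agree with $F$ in $U$ and with $E$ outside. Then
$$P(G;\overline U)\le P(F;U)+\mathcal H(\partial U).\tag{2.1}$$
If $U=B(x,s)$, then for almost every $s$ the last term can be replaced by $\mathcal H(\partial U\cap(E\triangle F))$.

A partition of $\mathbb T_L$ is called $\Lambda$-minimal if its periodic lift is. Dilation by $s$ turns $\Lambda$-minimality into $\Lambda/s$-minimality, so we take $\Lambda=1$ in this section.

### 2.1. Density estimates

**Proposition 2.1.** *There are $K$ and $\delta>0$, depending only on $d$, with the following property. Let $E$ be a $1$-minimal partition of $\mathbb R^d$, or of $\mathbb T_L$ with $L>2$, and let $\Sigma=\operatorname{supp}\mu_E$.*

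(a) *We have $P(E;B(x,r))\le Cr^{d-1}$ for $r\le1$, and at most $K$ cells meet any unit ball.*

(b) *The measure $\mu_E$ is the restriction of $\mathcal H$ to $\Sigma$. Up to a null set, each cell is a union of components of the complement of $\Sigma$, which we call* bubbles. *The partition into bubbles has the same perimeter measure and is $1$-minimal.*

(c) *Let $A$ be a cell or a bubble of finite volume. For some $n$ with $|A|/\omega_d\le n\le C|A|$, the set $\overline A$ is covered by $n$ unit balls and $A$ contains $n$ disjoint balls of radius $\delta$. Hence $\operatorname{Per}(A)\le C|A|$, at most $C|A|$ bubbles touch $A$, and $\operatorname{diam}A\le C|A|$ if $A$ is a bubble.*

(d) *Outside a closed $\mathcal H$-null set, $\Sigma$ is a $C^{1,\alpha}$ hypersurface with mean curvature bounded by $1$. If $d=3$, it obeys* Plateau's laws: *near each point it is the image of a plane, of three half-planes at $120^\circ$, or of the cone over the edges of a regular tetrahedron, under a $C^{1,\alpha}$ diffeomorphism whose differential at that point is an isometry.*

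The ideas behind this proposition are known. Elimination and local finiteness go back to Massari and Tamanini [13] and Tamanini and Congedo [19]; see also [10]. We give the proof because the constants must not depend on the number of cells.

Giving a ball to a single cell and using (2.1) shows that a $\Lambda$-minimal partition satisfies
$$P(E;B(x,r))\le(d+1)\omega_d\,r^{d-1},\qquad r\le1/\Lambda.\tag{2.2}$$

**Lemma 2.1 (Elimination).** *There is a decreasing sequence $\eta_k=\eta_k(d)\in(0,\omega_d)$ with the following property. If $E$ is $1$-minimal, $r\le1$, and $k$ cells cover $B(x,r)$ up to a set of measure at most $\eta_kr^d$, then no other cell meets $B(x,r/2)$.*

*Proof.* Let $U$ be the union of the other cells and $m(s)=|U\cap B(x,s)|$. Give $U\cap B(x,s)$ to the one among the $k$ cells that has the largest interface with $U$ in $B(x,s)$. By (1.2), for almost every $s<r$,
$$\tfrac1k\,|D1_U|(B(x,s))\le m'(s)+m(s).$$
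With $a=d\omega_d^{1/d}$, the isoperimetric inequality yields $a\,m^{(d-1)/d}\le(k+1)m'+km$.

Take $\eta_k=\big(a/(5d(k+1))\big)^d$. Then $km\le\frac a2m^{(d-1)/d}$, so $(m^{1/d})'\ge a/(2d(k+1))$ wherever $m>0$. If $m(r/2)>0$, integration gives $m(r)>\eta_kr^d$, a contradiction. ∎

**Lemma 2.2 (Compactness).** *Let $E^n$ be partitions of $\mathbb R^d$ with $\sup_nP(E^n;B)<\infty$ for every ball $B$. After relabeling and passing to a subsequence, there is a partition $E$ such that, for every ball $B$,*
$$|(E^n\triangle E)\cap B|\to0,\qquad P(E;B)\le\liminf_n P(E^n;B).$$
*If all $E^n$ are $\Lambda$-minimal, so is $E$. If $E^n$ is $\Lambda_n$-minimal with $\Lambda_n\to0$, then $E$ is $0$-minimal and $P(E^n;B(x,s))\to P(E;B(x,s))$ for almost every $s$.*

*Proof.* Label the cells by $0,1,\dots$ so that $\int_{E^n_i}e^{-|x|}dx$ is nonincreasing in $i$. For a fixed ball $B$ we then have $|E^n_i\cap B|\le C_B/(i+1)$. The isoperimetric inequality gives $\sum_i|E_i^n\cap B|^{(d-1)/d}\le C_B$. Hence $\sum_{i\ge k}|E_i^n\cap B|\le C_B'\,k^{-1/d}$, and the first assertion follows from $BV$ compactness and lower semicontinuity.

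We may assume that $\sum_n|(E^n\triangle E)\cap B|<\infty$ for every $B$. Then $\mathcal H((E^n\triangle E)\cap\partial B(x,s))\to0$ for every $x$ and almost every $s$. Let $E\triangle F\Subset B(x,s)$, and let $F^n$ equal $F$ in $B(x,s)$ and $E^n$ outside. For almost every such $s$, passing from $E^n$ to $F^n$ increases the perimeter by at most
$$P(F;B(x,s))-P(E^n;B(x,s))+o(1).\tag{2.3}$$
Since $|E^n\triangle F^n|\le|E\triangle F|+o(1)$, inequality (1.2) passes to the limit. The choice $F=E$ gives the last assertion. ∎

**Lemma 2.3.** *A $0$-minimal partition of $\mathbb R^d$ is locally finite.*

*Proof.* The measure $\mu_E$ is stationary. With $\nu$ the unit normal, the monotonicity formula [17, §17] reads
$$\frac{\mu_E(B(x,r))}{r^{d-1}}-\frac{\mu_E(B(x,s))}{s^{d-1}}=\int_{B(x,r)\setminus B(x,s)}\frac{(\nu\cdot(y-x))^2}{|y-x|^{d+1}}\,d\mu_E(y).$$
By (2.2) and Lemma 2.2, blow-ups at $x$ exist, are $0$-minimal, and have constant density ratio. Their cells are therefore cones. If one blow-up has finitely many cells, Lemma 2.1 shows that $E$ is finite near $x$. So it suffices to prove that every $0$-minimal partition $E$ into cones with vertex $0$ is finite.

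Let $Y$ be the space of translations that preserve every cell of $E$. We use downward induction on $\dim Y$. If $Y=\mathbb R^d$, there is only one cell. Otherwise let $x\in Y^\perp$ with $|x|=1$. Every blow-up at $x$ is invariant under $Y+\mathbb Rx$, and so is finite by induction. Thus only finitely many cells meet some neighborhood of the compact unit sphere of $Y^\perp$. Each cell is a $Y$-invariant cone, so it meets that neighborhood. ∎

*Proof of Proposition 2.1.* The estimates are local, so we work in $\mathbb R^d$.

(a) The first claim is (2.2). For the second, it suffices by a covering argument to find one $n=n(d)$ such that at most $n$ cells meet any ball of radius $n^{-2}$. If there is none, translation and dilation produce $(1/n)$-minimal partitions $E^n$ with more than $n$ cells meeting $B(0,1/2)$. A subsequence converges to a $0$-minimal partition. By Lemma 2.3, the limit has a finite number $k$ of cells meeting $B(0,1)$. By Lemma 2.1, at most $k$ cells of $E^n$ meet $B(0,1/2)$ for large $n$, a contradiction.

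(b) Apply Lemma 2.1 to the cells other than $E_i$ that meet $B(x,r)$. For $r\le1$ this gives
$$E_i\text{ meets }B(x,r/2)\quad\Longrightarrow\quad|E_i\cap B(x,r)|>\eta_Kr^d.\tag{2.4}$$
If $x\in\Sigma$, at least two cells meet $B(x,r/2)$. The relative isoperimetric inequality then gives $\mu_E(B(x,r))\ge cr^{d-1}$. Hence $\mathcal H$-almost every point of $\Sigma$ lies on an interface, and $|\Sigma|=0$. The label is constant on each bubble.

The boundary of a bubble lies in $\Sigma$, and a point belongs to the reduced boundaries of at most two bubbles. So the partition $E'$ into bubbles has $\mu_{E'}=\mu_E$. Given a competitor $F'$ for $E'$, replace each bubble label by the label of its cell. This yields a competitor $F$ for $E$ with $\mu_F\le\mu_{F'}$ and $E\triangle F\subset E'\triangle F'$. Thus $E'$ is $1$-minimal.

(c) By (b) it suffices to treat a cell $A$, which we take to be open. Let $x\in\overline A$. By (2.4), $|A\cap B(x,1/4)|\ge c$. The two-sided bounds on $\mu_E$ show that the points of $B(x,1/4)$ within distance $\delta$ of $\Sigma$ have total measure at most $C\delta$. For small $\delta=\delta(d)$, the set $A\cap B(x,1/2)$ therefore contains a ball of radius $\delta$.

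Now take a maximal $1$-separated set $x_1,\dots,x_n$ in $\overline A$. The balls $B(x_l,1)$ cover $\overline A$, and the balls $B(x_l,1/2)$ are disjoint. This proves the first statement. The others follow from (a), applied to $E'$.

(d) At a point of an interface, two cells have density $1/2$. By Lemma 2.1 no other cell is present nearby. There each of the two is an almost minimizer of the ordinary perimeter, so the interface is $C^{1,\alpha}$ [12, Theorem 21.8]. The curvature bound is the first variation of (1.2). The last claim is Taylor's theorem [21], in the form for $\Lambda$-minimal clusters given in [11]. It applies because $E$ is locally finite. ∎

**Remark.** A subset of $\mathbb T_L$ covered by $n<L/2$ unit balls lies in the interior of a fundamental cube, because each coordinate omits some value on the closed balls. We say that such a set *unwraps*.

### 2.2. Micro–macro inequalities

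**Proposition 2.2 (Insertion inequality).** *Let $A$ be a cell of any partition of $\mathbb T_L$, and let $0<t\le|A|$. Then $A$ can be split into two cells, one of volume $t$, so that the perimeter increases by at most $9d\,t^{(d-1)/d}$.*

*Proof.* Let $h=L/\lceil Lt^{-1/d}\rceil$, so that $t^{1/d}/2\le h\le t^{1/d}$. Let $A^{(1)}$ be the set of points where $A$ has density one. For a cube $Q$ of a grid of mesh $h$, let $a_Q=|A\cap Q|$, and let $b_Q$ be the sum of the $\mathcal H$-measures of $A^{(1)}$ on the $2d$ faces of $Q$. Averaging over translations of the grid, we may assume that $\sum b_Q\le(2d/h)\sum a_Q$.

Order the cubes with $a_Q>0$ by increasing $b_Q/a_Q$. The last inequality then holds for every initial segment. Take the shortest initial segment with $\sum a_Q\ge t$; it has $\sum a_Q\le t+h^d\le2t$. Trim its last cube by a coordinate hyperplane so that the resulting union $S$ satisfies $|A\cap S|=t$. The interface between $A\cap S$ and $A\setminus S$ lies in $A^{(1)}\cap\partial S$, whose measure is at most $4dt/h+h^{d-1}\le9d\,t^{(d-1)/d}$. ∎

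From now on we fix $T=(144d)^d$. Splitting off volume $T$ then costs at most $T/16$.

**Proposition 2.3 (Transfer inequality).** *There is $V=V(d)\ge T$ with the following property. Let $E$ be a $1$-minimal partition of $\mathbb T_L$, $L>2$, and call a cell* large *if its volume is at least $V$. One can attach numbers $p_i$ to the large cells so that the following holds. For all real $t_i$ that vanish except on large cells and satisfy $\tau:=\sum|t_i|\le2T$, there is a partition $E'$ with the same labels such that*
$$P(E')\le P(E)+\sum_ip_it_i+\frac{\tau^2}{100T},\tag{2.5}$$
$$\sum_k\Big||E'_k|-(1-\sigma)|E_k|-t_k\Big|\le\frac{\tau^2}{100T},\qquad\text{where }\sigma=L^{-d}\sum_it_i.\tag{2.6}$$

*Proof.* Let $V=m\omega_d$, with an integer $m$ to be chosen. By Proposition 2.1(c), each large cell $E_i$ contains $m$ disjoint balls $B(y_l,\delta)$. Fix $\rho\in C_c^\infty(B(0,\delta))$ with integral one, and put
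$$f_i=\frac1m\sum_{l=1}^m\rho(\cdot-y_l).$$
The supports are disjoint, so $\|f_i\|_{W^{d,2}}\le Cm^{-1/2}$.

Solve $\Delta\varphi_i=f_i-L^{-d}$ on $\mathbb T_L$, and set $X_i=\nabla\varphi_i$ and $X=\sum t_iX_i$. Parseval's identity gives $\|\nabla X\|_{W^{d,2}}\le C\tau m^{-1/2}$, with $C$ independent of $L$.

Tile the torus by congruent closed cubes $Q$ of side between $1$ and $2$. By Sobolev's inequality, $\sum_Q\sup_Q|\nabla X|^2\le C\tau^2/m$. Since $\mu_E(Q)+|Q|\le C$, we obtain
$$\sup|\nabla X|^2+\int|\nabla X|^2\,d\mu_E+\int|\nabla X|^2\,dx\le\frac{C\tau^2}m.\tag{2.7}$$

For large $m$ we have $\sup|\nabla X|\le1/2$, so $\Phi=\mathrm{id}+X$ is a diffeomorphism of $\mathbb T_L$. Let $E'=\Phi(E)$. The Jacobian of $\Phi$ is $1+\operatorname{div}X+O(|\nabla X|^2)$. Its tangential Jacobian on $\Sigma$ is $1+\operatorname{div}_\Sigma X+O(|\nabla X|^2)$. Moreover,
$$\int_{E_k}\operatorname{div}X\,dx=t_k-\sigma|E_k|.$$
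Define $p_i=\int\operatorname{div}_\Sigma X_i\,d\mu_E$. The area formula and (2.7) give (2.5) and (2.6) with errors $C\tau^2/m$. It remains to choose $m=m(d)$ large enough. ∎

## 3. Uniform local bounds for partitions with prescribed volumes

Let $M$ be $\mathbb T_L$ or $\mathbb R^d$, and consider partitions of $M$ with labels $0,\dots,N$. On the torus we prescribe positive volumes $v_0,\dots,v_N$ with sum $L^d$. In $\mathbb R^d$ we prescribe positive finite volumes $v_1,\dots,v_N$, and cell $0$ is the exterior. Let $I(v)$ be the infimum of the perimeter under these constraints, and let $v_*=\min_iv_i$. Sums and minima range over the prescribed volumes.

We state the result first and prove it at the end of the section.

**Theorem 3.1.** *There is $c_1=c_1(d)$ such that, with $\Lambda=c_1v_*^{-1/d}$, every partition $F$ with labels $0,\dots,N$ satisfies*
$$I(v)\le P(F)+\frac\Lambda2\sum_i\big||F_i|-v_i\big|.\tag{3.1}$$
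*Every minimizer $E$ is $\Lambda$-minimal. In particular, its interfaces have mean curvature at most $\Lambda$. Each cell of finite volume $v_i$ satisfies $\operatorname{Per}(E_i)\le Cv_iv_*^{-1/d}$ and touches at most $Cv_i/v_*$ bubbles, and each of its bubbles contains a ball of radius $cv_*^{1/d}$.*

**Remark.** For unit volumes the global estimate $I(v)\le CN$ is elementary. Inequality (3.1) is its differentiated form: it controls the effect of changing any single volume. The order $v_*^{-1/d}$ is sharp, as one round ball shows.

In the next two subsections $M=\mathbb T_L$ and $v_*\ge2V$. We fix a minimizer $E$, among all partitions with labels $0,\dots,N$, of
$$J(F)=P(F)+\frac12\sum_i\big||F_i|-v_i\big|.$$
It exists by $BV$ compactness. It is $1$-minimal, because $\sum_i\big||F_i|-|E_i|\big|\le2|E\triangle F|$ and any additional labels of a competitor can be merged into cell $0$. Hence Proposition 2.3 applies to $E$.

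### 3.1. Upper bounds for the pressures

**Lemma 3.1.** *Any two large cells of $E$ satisfy $|p_i-p_j|\le1/8$.*

*Proof.* Apply Proposition 2.3 with $t_i=T$ and $t_j=-T$. Then $\sigma=0$, and both errors are $T/25$. Split volume $T$ off $E_i'$ and give it the label $j$. The resulting volumes differ from those of $E$ by at most $T/25$ in total. By minimality of $E$,
$$0\le(p_i-p_j)T+\frac T{25}+\frac T{16}+\frac T{50}\le(p_i-p_j)T+\frac T8.$$
Now exchange $i$ and $j$. ∎

### 3.2. Exactness of the penalty

**Proposition 3.1.** *We have $|E_i|=v_i$ for every $i$.*

*Proof.* Suppose not. Let $S=\{j:|E_j|>v_j\}$, and choose $j_0\in S$ and $i$ with $|E_i|<v_i$. All cells with labels in $S$ are large.

*Case 1 ($E_i$ is large).* Take $t_i=t$ and $t_{j_0}=-t$ with small $t>0$. The penalty falls by $t+O(t^2)$. By Lemma 3.1, the perimeter rises by at most $t/8+O(t^2)$. This contradicts minimality.

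*Case 2 ($|E_i|<V$).* Then $v_i-|E_i|\ge T$. The total excess equals the total deficit, so $e=\sum_{j\in S}(|E_j|-v_j)\ge T$. For $j\in S$ put
$$w_j=\frac{|E_j|-v_j}e,\qquad t_j=T\,(1_{\{j=j_0\}}-w_j).$$
Then $\sigma=0$ and $\tau\le2T$, and Lemma 3.1 gives $\sum p_jt_j\le T/8$.

Perform this transfer, split volume $T$ off $E'_{j_0}$, and give it the label $i$. Up to a total error of $T/25$, cell $i$ gains $T$ and each cell $j\in S$ loses $Tw_j\le|E_j|-v_j$. Thus $J$ changes by at most
$$\frac T8+\frac T{25}+\frac T{16}-T+\frac T{50}<0,$$
again a contradiction. ∎

*Proof of Theorem 3.1.* On the torus with $v_*=2V$, Proposition 3.1 says that $\min J=I(v)$. By scaling, (3.1) holds on every torus with $\Lambda_0=(2V/v_*)^{1/d}$ in place of $\Lambda$. Set $\Lambda=2\Lambda_0$.

Now let $M=\mathbb R^d$, and suppose first that $F_1,\dots,F_N$ are bounded. Place them in a large torus $\mathbb T_L$, and put $v_0=L^d-\sum_{i\ge1}v_i\ge v_*$. The penalty term with $i=0$ is at most the sum of the others. Hence a minimizer $E^L$ on the torus has perimeter at most the right-hand side of (3.1).

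By Proposition 2.1(c), the cells $1,\dots,N$ of $E^L$ are covered by a number of balls of radius $1/\Lambda_0$ that is bounded independently of $L$. For large $L$ their union unwraps, which gives $I(v)\le P(E^L)$. This proves (3.1) for bounded cells. For general $F$ with finite right-hand side, truncate $F_1,\dots,F_N$ by balls $B(0,R)$, along radii $R\to\infty$ with $\mathcal H(\partial B(0,R)\setminus F_0)\to0$.

For a minimizer $E$, (3.1) gives $P(E)\le P(F)+\Lambda|E\triangle F|$. The remaining assertions follow from Proposition 2.1 by scaling. ∎

## 4. A regular solution of Kelvin's problem

We now leave the number of cells free and bound their volumes from above.

**Theorem 4.1.** *For every $d\ge2$ there are a constant $\Lambda_d$ and a locally finite partition $E$ of $\mathbb R^d$ with the following properties.*

(a) *Every cell is open and connected, has volume at most $1$, and contains a ball of radius $c$. Its diameter, its perimeter and its number of neighbors are at most $C$.*

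(b) *For every ball $B$ and every partition $F$ with $E\triangle F\Subset B$,*
$$P(E;B)\le P(F;B)+\Lambda_d\sum_i(|F_i|-1)_+.\tag{4.1}$$
*In particular, no compactly supported admissible change lowers the perimeter.*

(c) *For all $x\in\mathbb R^d$ and $R\ge1$,*
$$\big|P(E;B(x,R))-\kappa_d|B(x,R)|\big|\le CR^{d-1}.$$
*In particular, $E$ solves Kelvin's problem.*

(d) *Outside a closed $\mathcal H$-null set, the union $\Sigma$ of the cell boundaries is a real analytic hypersurface. Its mean curvature is locally constant and bounded by $\Lambda_d$. For $d=3$, $\Sigma$ obeys Plateau's laws at every point.*

### 4.1. Periodic minimizers

In this subsection it is convenient to replace the volume bound $1$ by $W=2V$. For partitions of $\mathbb T_L$ with any number of cells, put
$$G(F)=P(F)+\sum_i(|F_i|-W)_+,\qquad g(L)=L^{-d}\inf G.$$

**Lemma 4.1.** *There is $L_0=L_0(d)$ such that, for $L\ge L_0$, the functional $G$ has a $1$-minimal minimizer whose cells are bubbles, have diameter at most $C$, and unwrap. On $[L_0,\infty)$ the function $g$ is continuous, $g\le1/2$, and $g(2L)\le g(L)$.*

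*Proof.* A minimizer exists by the compactness argument of Lemma 2.2, with the cells ordered by volume. It is $1$-minimal, since the penalty changes by at most $|E\triangle F|$. Passing to its bubbles does not increase $G$.

No cell has volume above $2W$. Otherwise, splitting off a new cell of volume $T$ would lower $G$ by at least $T-T/16$. By Proposition 2.1(c), the cells have diameter at most $C$ and unwrap once $L\ge L_0$. Lifting them to $\mathbb T_{2L}$, with a separate label for each copy, gives $g(2L)\le g(L)$.

A grid of cubes with side between $W^{1/d}/2$ and $W^{1/d}$ gives $g\le2dW^{-1/d}\le1/2$. Finally, dilation by $s$ multiplies the perimeter by $s^{d-1}$ and changes the penalty by at most $|s^d-1|L^d$. So $g$ is continuous. ∎

**Proposition 4.1.** *Let $\ell\ge L_0$, and let $L$ be the largest minimum point of $g$ on $[\ell,2\ell]$. Then every cell of a minimizer $E$ of $G$ on $\mathbb T_L$ has volume at most $W$.*

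*Proof.* Since $g(2\ell)\le g(\ell)$, we have $L>\ell$. Suppose that $|E_i|>W$. Then $E_i$ is large.

First we inflate this cell. Apply Proposition 2.3 with $t_i=T$ and all other $t_k=0$. Then split volume $T$ off $E_i'$ as a new cell, which carries no penalty. Up to a total error of $T/100$, each old cell now has volume $(1-\sigma)|E_k|\le|E_k|$. By minimality,
$$0\le p_iT+\frac T{100}+\frac T{16}+\frac T{100},\qquad\text{so}\qquad p_i\ge-\frac18.$$

Next we deflate it. Apply Proposition 2.3 with $t_i=-t$ for small $t>0$. Then contract the torus by the factor $s=(1+tL^{-d})^{-1/d}<1$. This gives a partition $E''$ of $\mathbb T_{sL}$. Up to a total error $O(t^2)$, cell $i$ has lost volume $t$ and the other volumes are unchanged. Contraction does not increase perimeter, so
$$G(E'')\le G(E)+\frac t8-t+O(t^2).$$
On the other hand, $sL\in[\ell,2\ell]$ and $(sL)^d=L^d-t+O(t^2)$. By the choice of $L$,
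$$G(E'')\ge g(L)(sL)^d\ge G(E)-\frac t2+O(t^2).$$
These two estimates are incompatible for small $t$. ∎

### 4.2. Lower bounds

Contract all lengths by the factor $W^{-1/d}$ and put $\Lambda_d=W^{1/d}$. We keep the symbols $G$, $g$ and $L_0$ for the rescaled objects, so that
$$G(F)=P(F)+\Lambda_d\sum_i(|F_i|-1)_+.$$
Let $\gamma=\inf_{L\ge L_0}g(L)$.

Lift the minimizers of Proposition 4.1 to $\mathbb R^d$, giving each bubble its own label. We obtain periodic admissible partitions with perimeter density arbitrarily close to $\gamma$. Hence $\kappa_d\le\gamma$. Averaging over their translates also shows the following: for every bounded open set $U$ and every $\eta>0$, some admissible partition $H$ satisfies
$$P(H;U)\le(\gamma+\eta)|U|.\tag{4.2}$$

**Proposition 4.2.** *We have $\gamma=\kappa_d$. Moreover, for every partition $F$ of $\mathbb R^d$ and every ball $B$ of radius $R\ge1$,*
$$P(F;B)+\Lambda_d\sum_i(|F_i\cap B|-1)_+\ge\kappa_d|B|-CR^{d-1}.\tag{4.3}$$

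*Proof.* Let $Q$ be the open cube of side $L=2R+L_0$ concentric with $B$. Use $F$ in $B$. In $U=Q\setminus\overline B$, use a partition satisfying (4.2), with new labels. Identifying opposite faces of $Q$ gives a partition of $\mathbb T_L$, so
$$\gamma L^d\le P(F;B)+\Lambda_d\sum_i(|F_i\cap B|-1)_++(\gamma+\eta)|U|+\mathcal H(\partial B)+dL^{d-1}.$$
Letting $\eta\to0$ gives (4.3) with $\gamma$ in place of $\kappa_d$. For admissible $F$ this implies $\theta(F)\ge\gamma$. Hence $\gamma=\kappa_d$. ∎

*Proof of Theorem 4.1.* Take the minimizers of Lemma 4.1 on the tori of Proposition 4.1, with periods $L_n\to\infty$. Let $E^n$ be their lifts, with a separate label for each bubble. They are admissible and $\Lambda_d$-minimal, and their cells have diameter at most some $D=D(d)$. By (2.2) and Lemma 2.2, a subsequence converges to a partition $E$ with the same three properties.

We first prove (4.1) for $E$. Let $E\triangle F\Subset B(0,s)$, with $s$ chosen so that (2.3) holds, and put $R=s+D+2$. For large $n$, regard $B(0,R)$ as a subset of $\mathbb T_{L_n}$. Replace the torus minimizer by $F$ in $B(0,s)$, and give new labels to those of its cells that do not meet $B(0,s+1)$. Call the result $F^n$.

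The cells with new labels have volume at most one. Every other cell lies in $B(0,R)$ and satisfies
$$|F_i^n|\le|F_i|+|(E_i^n\setminus E_i)\cap B(0,R)|.$$
The sum over $i$ of the last terms tends to zero. Minimality for $G$ and (2.3) therefore give
$$P(E^n;B(0,s))\le P(F;B(0,s))+\Lambda_d\sum_i(|F_i|-1)_++o(1).$$
Lower semicontinuity yields (4.1).

Next, let $E'$ be the partition of $E$ into bubbles. It also satisfies (4.1). Indeed, let $F'$ differ from $E'$ only in $B(0,s)$. Define $F$ to agree with $E$ on the cells of $E$ that do not meet $B(0,s+1)$, and with $F'$, under new labels, everywhere else. Then $E\triangle F$ is bounded, $\mu_F=\mu_{F'}$, and the penalty of $F$ is at most that of $F'$. So (4.1) for $E$ implies (4.1) for $E'$.

Replace $E$ by $E'$. This proves (b), and (a) follows from Proposition 2.1(c).

The lower bound in (c) is (4.3). For the upper bound, insert into $B=B(x,R)$ a partition satisfying (4.2), with new labels. The result is admissible, so (4.1) and (2.1) give
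$$P(E;B)\le(\kappa_d+\eta)|B|+\mathcal H(\partial B).$$
Now let $\eta\to0$. (This cut-and-paste comparison follows [1]; see also [4, Chapter 2].)

For (d), use Proposition 2.1(d). Near a regular point only two cells are present, and by (b) their interface minimizes area under changes that preserve volume. It therefore has constant mean curvature [12, Theorem 17.20], and it is analytic by elliptic regularity. ∎

## 5. Unit volumes and the local behavior of arbitrary solutions

We first restore the exact volume constraint without losing regularity. The idea of taking the missing volume from a sparse set of distant cells is Morgan's [15]. The interior balls of Theorem 4.1(a) let us do so without touching $\Sigma$.

**Theorem 5.1.** *Kelvin's problem has a locally finite solution whose cells are open, bounded and of volume exactly one, each with at most $C$ components. The union of their boundaries consists of the set $\Sigma$ of Theorem 4.1 and a locally finite family of round spheres, disjoint from $\Sigma$ and from one another. Hence it is a real analytic hypersurface of locally constant mean curvature outside a closed $\mathcal H$-null set, and for $d=3$ it obeys Plateau's laws everywhere.*

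*Proof.* Enumerate the cells of Theorem 4.1 as $E_0,E_1,\dots$. For some integer $q=q(d)$, each $E_i$ contains a closed ball $B_i$ of volume $1/q$.

Choose distinct indices $h(i,l)>i$, for $i\ge0$ and $1\le l\le q$, and call the corresponding cells *hosts*. We choose them so sparsely that only $O(\log R)$ hosts meet $B(0,R)$.

We proceed by induction on $i$. Let $b_i\le1/q$ be the volume that has been taken from $E_i$. It is zero unless $E_i$ is a host, and in that case it was determined at an earlier step. Put $e_i=1-|E_i|+b_i\in[0,1)$. For each $l$, give the label $i$ to the ball of volume $e_i/q$ concentric with $B_{h(i,l)}$.

Every cell now has volume one and at most $q+1$ components. The perimeter added in $B(0,R)$ is $O(\log R)$, so the density is still $\kappa_d$. ∎

**Remark.** In Theorems 4.1 and 5.1 the perimeter equals the Hausdorff measure of the union of the topological boundaries. The partition of Theorem 5.1 is therefore also a minimizer in the precise sense of [15]. We do not claim that it is minimal under compactly supported changes.

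A solution remains a solution after any admissible change in a bounded set, so solutions need not be regular everywhere. The next result shows that every solution nearly satisfies (1.2), with the universal constant, in most places.

**Theorem 5.2.** *Let $F$ be any solution of Kelvin's problem, and let $\varepsilon>0$. Let $Z_\varepsilon$ be the set of points $x$ for which some partition $F'$, with $F\triangle F'\Subset B=B(x,1/\Lambda_d)$, satisfies*
$$P(F';B)+\Lambda_d|F\triangle F'|<P(F;B)-\varepsilon.$$
*Then $|Z_\varepsilon\cap B(0,R)|=o(R^d)$.*

*Proof.* Suppose that $|Z_\varepsilon\cap B(0,R)|\ge\beta R^d$ for some $\beta>0$ and arbitrarily large $R$. For such $R$, the ball $B'=B(0,R+1)$ contains at least $c\beta R^d$ disjoint balls of the above kind. Make all the corresponding changes at once, and call the result $F''$.

Since $F$ is admissible, $\sum_i(|F_i''\cap B'|-1)_+\le|F\triangle F''|$. Applying (4.3) to $F''$ gives
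$$\kappa_d|B'|-CR^{d-1}\le P(F;B')-c\beta\varepsilon R^d.$$
This contradicts $\theta(F)=\kappa_d$. ∎

**Corollary 5.1.** *Every periodic solution of Kelvin's problem is $\Lambda_d$-minimal, whatever its lattice and its number of cells per period. In particular, the bounds in Theorem 4.1(a) hold for each of its bubbles.*

*Proof.* Each $Z_\varepsilon$ is open, periodic and of density zero, hence empty. Now apply Proposition 2.1. ∎

**Remark.** It remains open whether the foam of Theorem 4.1 can be chosen with all volumes equal to one. Two cells that share an interface have total volume greater than one, since otherwise they could be merged. For $d=2$ the honeycomb theorem [9] gives an affirmative answer.
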